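\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pt}{\operatorname{Tr}_1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\tG}{\widetilde G}
\newcommand{\tT}{\widetilde T}
\newcommand{\tg}{\widetilde g}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\Ch}{\mathsf C}
\newcommand{\II}{\mathbb I}
\newcommand{\BB}{\mathbb B}

\begin{document}
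\title{Energy diffusion up to the dynamical localization time\\
in periodically driven random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an $N\times N$ GUE Hamiltonian under a harmonic GUE drive of amplitude
$\lambda$ and frequency $\omega\gg N^{-1}$. Basko, Skvortsov and Kravtsov predicted
that such a system exchanges energy with the drive diffusively until a time of order
$\lambda^2N^2$, when dynamical localization sets in. We prove the diffusive half of
this prediction, up to factors $N^\eps$. The number of absorbed photons diffuses at
the golden rule rate for $\lambda^{-2}\ll t\ll\min\{\lambda^2N^2,(\lambda\omega)^{-2}\}$,
and Floquet states are spread, in the bulk, over at least
$\min\{\lambda^2N,\omega^{-1}\}$ photon numbers. The drive may have any polarization,
including the linear one, if $\lambda^2\ll\omega$. For circular polarization this
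restriction is not needed. The proof is based on a stochastic flow along which we
control the partial transpose of the Floquet resolvent.
\end{abstract}

\section{Introduction}
In \cite{CCIF}, Casati, Chirikov, Izrailev and Ford observed that a periodically kicked
quantum rotor follows the classical diffusion in energy for a finite time only. This
effect is called \emph{dynamical localization}. The time at which it sets in was
estimated in \cite{CIS}, and the effect was interpreted in \cite{FGP} as Anderson
localization in energy space.

The standard model of a generic driven chaotic system is a time-dependent random matrix
\cite{W88}. For a periodic drive, dynamical localization was predicted by Wilkinson and
Austin \cite{WA}. Basko, Skvortsov and Kravtsov developed a quantitative theory for
$H_0+V\cos\omega t$, first for the GOE \cite{BSK} and then for the GUE \cite{SBK}.
Suppose that $H_0$ and $V$ are $N\times N$, with norms of order $1$ and $\lambda$. The
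level spacing is then $\delta\asymp N^{-1}$, and the golden rule transition rate is
$\Gamma\asymp\lambda^2$. A non-rigorous sigma model calculation shows that the quantum
correction to the absorption rate becomes comparable to the rate itself at time
\[
t_*=\frac{\pi^3\Gamma}{2\delta^2}\asymp\lambda^2N^2 .
\]
For $\omega,\Gamma\gg\delta$, this leads to the following conjectural picture.
\begin{itemize}
\item If $\lambda^{-2}\ll t\ll t_*$, the number of absorbed photons is a random walk
with the golden rule rate. Floquet states extend over at least
$\lambda\sqrt{t_*}\asymp\lambda^2N$ photon numbers.
\item If $t\gg t_*$, the diffusion has stopped. Floquet states are localized on the
scale $\lambda^2N$.
\end{itemize}
Note that $t_*$ is much larger than the Heisenberg time $N$ of $H_0$. In a finite matrix
the walk may also reach the spectral edge before $t_*$. This takes a time of order
$(\lambda\omega)^{-2}$.

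After a Fourier transform in time, the driven system becomes a block tridiagonal
operator. The conjecture therefore resembles the one for one-dimensional random band
matrices, which is now a theorem. Dubova and Yang \cite{DY} obtained quantum diffusion
for band width $W\gg N^{8/11}$, Yau and Yin \cite{YY} reached the optimal condition
$W\gg N^{1/2}$, and Drogin \cite{Dr} proved localization on the other side. See
\cite{ER} for general entries, \cite{Fu,Yin} for block Anderson models, and
\cite{OA,YaY} for the Anderson model. In all these works the randomness at distant
sites is independent. In the driven system, every block is built from the same two or
three matrices. General results on matrices with repeated blocks \cite{AEKN,BBvH} do not
reach the spectral scale $1/t_*\ll1/N$. We know of no earlier rigorous result on the
time scale $t_*$.

In this paper we prove the first half of the conjecture, with the predicted exponents.
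Our results cover the GUE model $H_0+V\cos\omega t$ of \cite{SBK} in the regime
$\delta\ll\Gamma\ll\omega$, and a circularly polarized drive also when
$\Gamma\gtrsim\omega$. We show as well that our resolvent estimates are false beyond
$t_*$. We do not prove the second half of the conjecture.

We realize the matrices as Brownian motions and move the spectral parameter along a
random characteristic, as von Soosten and Warzel \cite{vSW} did for Wigner matrices. The
product of two resolvents then solves a noisy Riccati equation. The analysis of this
equation by a stopping time is due to \cite{DY}, and the use of the Ward identity to
cancel its unstable mode is due to \cite{YY}. Running the flow scale by scale, with a
self-consistent correction of the spectral parameter, appears in \cite{OA,YaY}. Lai and
Yang closed a flow at the level of two resolvents by using norms of resolvent blocks
(see the account in \cite[Section 1.2]{YaY}).

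The new difficulty is that repeated blocks make the noise add up coherently. We show
that its relative size is $N^{-1}$ times the norm of the \emph{partial transpose} of
the resolvent. We bound this norm together with two other flattenings of the resolvent,
regarded as a tensor with four indices. (Flattenings play a similar role in matrix chaos
inequalities \cite{BLNvH}.) The bounds close through an inequality between completely
positive maps, which can be iterated until the random part of the two-resolvent product
is negligible.

\section{Main results}
Let $A,B,C$ be independent $N\times N$ GUE matrices whose entries have variance $1/N$.
Set
\[
H(\theta):=\sqrt{1-\lambda^2}\,A+\lambda_1B\cos\theta+\lambda_2C\sin\theta,\qquad
\lambda^2:=\tfrac12(\lambda_1^2+\lambda_2^2)\in(0,\tfrac12].
\]
The Hamiltonian at time $t$ is $H(\theta+\omega t)$. The polarization is linear if
$\lambda_2=0$ and circular if $\lambda_1=\lambda_2$. We write $c:=\lambda^2/2$ and
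$c':=(\lambda_1^2-\lambda_2^2)/4$. All parameters may depend on $N$. We always assume
that, for some fixed $\eps>0$,
\begin{equation}\label{A}
\omega\ge N^{-1+\eps},\qquad |c'|\le N^{-2\eps}\omega .
\end{equation}

We write $\av X:=N^{-1}\tr X$ for $N\times N$ matrices. The operator norm is $\|\cdot\|$
and the Hilbert--Schmidt norm is $\|\cdot\|_2$. The semicircle law is
$d\sigma=\pi^{-1}\varrho(E)dE$, where $\varrho(E):=\sqrt{1-E^2/4}$. Its Stieltjes
transform $m(z)$ solves $m+m^{-1}=-z$.

\begin{defn}
An event holds with high probability if its probability is $1-O(N^{-D})$ for every $D$.
We write $X\prec Y$ if, for every $a>0$, we have $X\le N^aY$ with high probability,
uniformly in all parameters. A quantity is \emph{negligible} if its norm is
$\prec N^{-D}$ for every $D$.
\end{defn}

\subsection{Energy diffusion}
Let $U(t;\theta)$ solve $i\partial_tU=H(\theta+\omega t)U$ with $U(0;\theta)=1$. Fix a
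bounded continuous real function $f$, which selects the initial energy, and expand
\[
U(t;\theta)f(H(\theta))=\sum_{k\in\mathbb Z}U_k(t)e^{-ik\theta},\qquad
p_k(t):=\av{U_k(t)^*U_k(t)} .
\]
Up to normalization, $p_k(t)$ is the probability that $k$ photons, of total energy
$k\omega$, have been absorbed by time $t$ \cite{Sh}.

\begin{theorem}\label{t:dyn}
Assume \eqref{A} and
$N^\eps\lambda^{-2}\le t\le N^{-\eps}\min\{\lambda^2N^2,(\lambda\omega)^{-2}\}$.
For every fixed $\xi\in\mathbb R$, we have, in probability as $N\to\infty$,
\[
\sum_kp_k(t)\exp\Big(\frac{i\xi k}{\lambda\sqrt t}\Big)\longrightarrow
\int f(E)^2e^{-\xi^2\varrho(E)}\,d\sigma(E).
\]
\end{theorem}
Thus, for initial energy $E$, the photon number is asymptotically Gaussian with variance
$2\lambda^2\varrho(E)t$. This is the golden rule value, since absorption and emission
each have rate $\lambda^2\varrho(E)$.

\subsection{Resolvent estimates and delocalization of Floquet states}
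The Floquet Hamiltonian is $\cK:=H(\theta)-i\omega\partial_\theta$ on
$L^2(\mathbb R/2\pi\mathbb Z;\mathbb C^N)$. We identify this space with
$\ell^2(\mathbb Z)\otimes\mathbb C^N$ through $\psi(\theta)=\sum_x\psi_xe^{-ix\theta}$.
The spectrum of $\cK$ is $\omega$-periodic, with $N$ eigenvalues per period. For
$E\in\mathbb R$ and $\eta>0$, let $\cG:=(\cK-E-i\eta)^{-1}$, with $N\times N$ blocks
$\cG_{xy}$. Put
\[
E_x:=E+x\omega,\qquad m_x:=m(E_x+i\eta),\qquad\rho_x:=\im m_x,\qquad
\ell:=1+\sqrt{c/\eta}.
\]
Here $\ell$ is the distance that the walk covers in time $1/\eta$. With $\Delta$ the
discrete Laplacian on $\mathbb Z$, define
\[
\cT_{xy}:=\av{\cG_{xy}(\cG_{xy})^*},\qquad\Theta:=(\eta/\rho-c\Delta)^{-1}.
\]
Fix $\kappa\in(0,1)$, and call $\BB:=\{x:|E_x|\le2-\kappa\}$ the bulk.

\begin{theorem}\label{t:res}
Assume \eqref{A} and
\begin{equation}\label{B}
N\ell\eta\ge N^\eps,\qquad\ell\omega\le N^{-\eps},\qquad\eta\le N^{-\eps}.
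\end{equation}
The following hold uniformly in $E$.
\begin{itemize}
\item[(a)] For $x\in\BB$, we have $|\av{\cG_{xx}}-m_x|\prec N^{-\eps}$ and
$\|\cG_{xx}\|\prec\omega^{-1}+(\ell\eta)^{-1}$.
\item[(b)] For $y\in\BB$ and fixed $a>0$, the sum $\sum_{|x-y|\ge N^a\ell}\cT_{xy}$ is
negligible.
\item[(c)] $\|1_\BB(\cT-\Theta)1_\BB\|\prec N^{-\eps}\eta^{-1}$.
\end{itemize}
\end{theorem}
The norm of $\Theta$ is of order $\eta^{-1}$, so (c) identifies the leading term. For
$\eta\le c$, the first condition in \eqref{B} says that
$\eta^{-1}\lesssim N^{-2\eps}t_*$.

\begin{corollary}
Assume \eqref{A}. Simultaneously for all $E$ and all unit vectors with $\cK\psi=E\psi$,
\[
\max_{x\in\BB}\|\psi_x\|^2\prec\omega+(\lambda^2N)^{-1}.
\]
\end{corollary}
\begin{proof}
Let $\zeta:=\min\{\lambda^2N,\omega^{-1}\}$, and fix $a\in(0,\eps)$. If
$\zeta\le N^{3a}$, then $\|\psi_x\|^2\le N^{3a}/\zeta$ trivially. Otherwise take
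$\eta:=cN^{4a}\zeta^{-2}$. Then $\ell\asymp N^{-2a}\zeta$, and \eqref{A} and \eqref{B}
hold with $a$ in place of $\eps$. By periodicity we may assume $E\in[0,\omega]$. Since
$\cG$ is $\eta^{-2}$-Lipschitz in $E$, a union bound gives Theorem \ref{t:res}(a) for
all such $E$ at once. Now $\im\cG\ge\eta^{-1}\psi\psi^*$ and $\zeta\omega\ge c$. Hence
$\|\psi_x\|^2\le\eta\|\cG_{xx}\|\prec\eta/\omega+1/\ell\lesssim N^{4a}/\zeta$. This
suffices because $a$ is arbitrary.
\end{proof}

\subsection{Outline of the paper}
In Section \ref{s:flow} we construct the flow and prove Theorems \ref{t:dyn} and
\ref{t:res}, assuming a bound on the flattenings of the resolvent (Proposition
\ref{p:Q}). That bound is proved in Section \ref{s:Q}. Section \ref{s:opt} discusses
optimality. Appendix \ref{s:aux} contains the deterministic estimates and a matrix
martingale inequality.

\section{The SDE flow}\label{s:flow}
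Until the proof of Theorem \ref{t:dyn}, we assume \eqref{A} and \eqref{B}. They imply
\[
\eta\gtrsim N^{-2},\qquad c\omega^2\le N^{-2\eps}\eta,\qquad
|c'|\le\eta_*:=\min\{c,\omega\}.
\]

\subsection{A finite model}
Let $\II:=\{x:|E_x|\le2-\kappa/2\}$ and $L:=|\II|\asymp\omega^{-1}$. On $\II$ we have
$\rho_x\asymp1$. Let $M_L$ denote the matrices indexed by $\II$, with matrix units
$e_{xy}$ and inner product $(b,b'):=\tr b^*b'$. We identify vectors with diagonal
matrices, and $b\in M_L$ with $b\otimes1\in M_L\otimes M_N$. For a block matrix $X$, we
let $\av X\in M_L$ have entries $\av{X_{xy}}$.

For a linear map $\Phi$ on $M_L$, we write $\|\Phi\|$ for the norm induced by
$\|\cdot\|_2$, and $\|\Phi\|_\infty$ for the norm induced by the operator norm. If
$\Phi$ is completely positive, both are at most $\max\{\|\Phi(1)\|,\|\Phi^*(1)\|\}$. The
Choi matrix of $\Phi$ is $\Ch(\Phi)_{(x,y),(x',y')}:=\Phi(e_{yy'})_{xx'}$. It is
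positive semidefinite exactly when $\Phi$ is completely positive. For an interval
$I\subset\II$, set $\Pi_I(b):=1_Ib1_I$.

A block matrix $X$ is \emph{$r$-local} if, for each $a>0$, the blocks $X_{xy}$ with
$|x-y|\ge N^ar$ are negligible. A map $\Phi$ is $r$-local if $\Phi(e_{yy'})_{xx'}$ is
negligible whenever $|x-y|+|x'-y'|\ge N^ar$. All our norms are polynomially bounded.
Locality is therefore preserved by products, and by Neumann series whose ratio is at
most a negative power of $N$.

Let $V$ be the compression of $e^{i\theta}$ to $\II$. Let $a_1,a_2,a_3$ be the
compressions of $\sqrt{1-\lambda^2}$, $\lambda_1\cos\theta$ and $\lambda_2\sin\theta$.
For each endpoint $x$ of $\II$, with outer neighbor $x'$, we add the matrix
$(c\rho_{x'}/\rho_x)^{1/2}e_{xx}$. Call these two matrices $a_4,a_5$. Note that
$\rho_{x'}\le\rho_x$. Let $w_1,\dots,w_5$ be independent GUE Brownian motions with
$(w_1,w_2,w_3)(1)=(A,B,C)$, and set
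\[
W_u:=\sum_ja_j\otimes w_j(u),\qquad S(b):=\sum_ja_jba_j .
\]
Then $dW\,X\,dW=S(\av X)\,du$. We have $\|S-1\|_\infty\lesssim c$ and $S=S_0+S'$, where
\[
S_0(b):=(1-2c)b+c(VbV^*+V^*bV)+a_4ba_4+a_5ba_5,\qquad S'(b):=c'(VbV+V^*bV^*).
\]
The maps $S$ and $S_0$ are completely positive and self-adjoint. Since $S_0(1)\le1$ and
$c\le1/4$, the spectrum of $S_0$ lies in $[0,1]$. The boundary terms were chosen so that
$S_0(\rho)=\rho+O(c\omega^2)$ on all of $\II$.

For $u\in[0,1]$, put
\[
\eta_u:=\eta+1-u,\qquad\ell_u:=1+\sqrt{c/\eta_u},\qquad
q_u:=L+(\ell_u\eta_u)^{-1}\lesssim N^{1-\eps}.
\]
Both $\ell_u$ and $q_u$ increase with $u$. Let $Z_u^0:=-m^{-1}-uS_0(m)$. Its imaginary
part is $\Gamma^0_u:=\eta+\rho-uS_0(\rho)\asymp\eta_u$. Except at the two endpoints,
$(Z^0_1)_x=E_x+i\eta+O(c\omega^2)$.

To account for $S'$, we correct $m$ to first order. Taking imaginary parts in
$m_x^{-1}-m_y$ shows that
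\begin{equation}\label{e:gap}
|m_x^{-1}m_y^{-1}-1|\gtrsim1 .
\end{equation}
Define $M:=m+M_1$, where $(M_1)_{xy}:=S'(m)_{xy}/(m_x^{-1}m_y^{-1}-1)$. The matrix $M_1$
is supported on $|x-y|=2$ and has norm $O(|c'|)$. The spectral parameter and the
resolvent along the flow are
\[
Z_u:=Z_1^0+(1-u)S(M),\qquad G_u:=(W_u-Z_u)^{-1}.
\]
Expanding $M^{-1}$, and using $S(M_1)=M_1+O(c|c'|)$, we find
\begin{equation}\label{e:Z}
Z_0=-M^{-1}+O(c|c'|),\qquad\Gamma_u:=\im Z_u=\Gamma_u^0+O(|c'|\eta_u).
\end{equation}
We follow the quantities
\[
g_u:=\av{G_u},\qquad T_u(b):=\av{G_ubG_u^*},\qquad T^+_u(b):=\av{G_ubG_u}.
\]
The last two approximately solve $\partial_uT=TST$. The solution operator of this
equation is $R_h(\Phi):=\Phi(1-hS\Phi)^{-1}$. We compare $T_u$ with
\[
\Theta_u:=(\mathcal W-uS_0)^{-1},\qquad\mathcal W(b):=m^{-1}b\,\overline m^{-1}.
\]
The next lemma is proved in Appendix \ref{s:aux}.

\begin{lemma}\label{l:theta}
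The following hold for $u\in[0,1]$.
\begin{itemize}
\item[(a)] $\Theta_u$ is completely positive and $\ell_u$-local, and
$\Theta_u(\Gamma_u^0)=\Theta_u^*(\Gamma_u^0)=\rho$.
\item[(b)] $\Theta_u$ preserves the diagonal matrices and their orthogonal complement.
On the complement its norm is $O(L)$. On diagonal matrices it is real symmetric, and
\[
\Theta_u^{-1}(\rho f)=\Gamma^0_uf+u\mathcal Df,\qquad
(\mathcal Df)_x:=c\sum_{y\in\II,\,|y-x|=1}\rho_y(f_x-f_y).
\]
\item[(c)] $\|\Ch(\Pi_I\Theta_u)\|\prec\min\{q_u,|I|(\ell_u\eta_u)^{-1}\}$.
\item[(d)] $\|R_u(T_0^+)\|\lesssim1$. If $\eta_u\ge N^{-\eps/2}\eta_*$, then
$\|R_u(T_0)-\Theta_u\|\lesssim N^{-\eps}(1+\eta_*/\eta_u)\eta_u^{-1}$.
\end{itemize}
\end{lemma}

\subsection{Flattenings and basic resolvent estimates}
For a block matrix $X$, define the partial trace $\pt X:=\sum_xX_{xx}\in M_N$ and the
partial transpose $(X^\sP)_{xy}:=X_{yx}$. The realignment $X^\sR$ is the $L^2\times N^2$
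matrix whose rows are the blocks $X_{xy}$. For $k\ge1$, we maximize over intervals to
define
\[
Q_k(X):=\max_{|I|\le k}\Big\{\|\pt(1_IX)\|+\|(1_IX)^\sP\|+N^{-1}\|(1_IX)^\sR\|^2\Big\}.
\]
Splitting intervals gives $Q_{k'}\lesssim(k'/k)Q_k$ for $k'\ge k$. Clearly
$\|X^\sP\|\le Q_L(X)$. If $X$ is $r$-local and $k\ge N^ar$, then $X^\sP$ is essentially
block tridiagonal on the scale $k$. In that case $\|X^\sP\|\lesssim Q_k(X)$ up to a
negligible error.

We also use the norm $\tn X:=\max\{\|\av{XX^*}\|,\|\av{X^*X}\|\}^{1/2}$, which is
invariant under partial transposition. By Cauchy--Schwarz, duality and interpolation,
\begin{equation}\label{e:cs}
\text{the map }b\mapsto\av{XbX'}\text{ has both norms at most }\tn X\,\tn{X'}.
\end{equation}

\begin{lemma}\label{l:static}
Let $G=(W-Z)^{-1}$, where $W$ is Hermitian, $Z\in M_L$, $\im Z\gtrsim\eta_u$ and
$\|\av G\|\lesssim1$. Let $X,X'\in\{G,G^*\}$, and let $D$ be a block matrix with
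$\|D\|=\gamma\eta_u$. Then
\begin{gather}
\|G\|+\tn G^2\lesssim\eta_u^{-1},\qquad
\|\pt(1_IXX^*)\|\lesssim\eta_u^{-1}\|\pt(1_IG)\|,\label{e:ward}\\
\tn{XDX'}\lesssim\gamma\eta_u^{-1/2},\quad\|(XDX')^\sP\|\lesssim\gamma Q_L(G),\quad
Q_L(XDX')\lesssim(\gamma+\gamma^2)Q_L(G).\label{e:prod}
\end{gather}
Suppose further that $D\in M_L$ and $\gamma\le N^{-\eps/4}$. Let $G':=(W-Z-D)^{-1}$. Then
\[
\av{G'}-\av G=\av{GDG}+O(\gamma^2)=O(\gamma),\qquad Q_L(G'-G)\lesssim\gamma Q_L(G).
\]
The maps $T,T^+$ built from $G'$ and from $G$ differ by $O(\gamma/\eta_u)$. If $G$ and
$D$ are $r$-local, so is $G'$.
\end{lemma}
\begin{proof}
The Ward identity $\im G=G(\im Z)G^*=G^*(\im Z)G$ gives \eqref{e:ward}, and the first
bound in \eqref{e:prod} follows. For vectors $v_y,v'_x\in\mathbb C^N$, Cauchy--Schwarz
gives
\[
\Big|\sum_{x,y}v_y^*(XDX')_{xy}v'_x\Big|\le\|D\|
\Big(\sum_yv_y^*\pt(XX^*)v_y\Big)^{\frac12}
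\Big(\sum_xv_x'^*\pt(X'^*X')v'_x\Big)^{\frac12}.
\]
This bounds the partial transposes. The same argument, applied to
$\sum_{x\in I}v^*(XDX')_{xx}v'$, bounds the partial traces. For the realignment, take
$b\in M_L$ and $b'\in M_N$ of unit Hilbert--Schmidt norm. Then
\[
|\tr((b\otimes b')XDX')|\le\|D\|\,\|(1\otimes b')X\|_2\|X'b\|_2
\le\|D\|\,\|\pt(XX^*)\|^{\frac12}N^{\frac12}\tn{X'}.
\]
This proves \eqref{e:prod}. The remaining claims follow from $G'-G=G(D+DG'D)G$, from
\eqref{e:cs}, and from the Neumann series.
\end{proof}

\subsection{The induction and the stopping time}
Let $C_0\ge3$ be the constant in Lemma \ref{l:ric} below. It depends only on $\kappa$.
Fix an integer $J$, and set $K:=(\eta_0/\eta)^{1/J}$. Then
$N^{\eps/J}\le K\lesssim N^{2/J}$. We take $J$ so large that $K^{C_0+10}\le N^{\eps/4}$.
We divide $[0,1]$ into $J$ steps, in each of which $\eta_u$ decreases by the factor $K$.
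The error parameter is
\[
\delta_u:=\min\big\{(N^{-1}+c|c'|)\eta_u^{-1},\,KN^{-\eps}\big\}.
\]

\begin{theorem}\label{t:ind}
At each of the $J+1$ division points $s$, the following hold.
\begin{itemize}
\item[(i)] $G_s$ is $\ell_s$-local.
\item[(ii)] $Q_L(G_s)\prec q_s$ and $Q_{\ell_s}(G_s)\prec\eta_s^{-1}$.
\item[(iii)] $\|g_s-M\|\prec K\delta_s$.
\item[(iv)] $\|T_s^+\|\prec1+N^{-\eps/2}\eta_s^{-1}$.
\item[(v)] $\|T_s-\Theta_s\|\prec\chi\eta_s^{-1}$, where $\chi:=K^{C_0+2}N^{-\eps}$.
\item[(vi)] If $\eta_s>\eta_*/K$, then $\|T_s-R_s(T_0)\|\prec K^{C_0}\delta_s\eta_s^{-1}$.
\end{itemize}
\end{theorem}

At $s=0$, the matrix $G_0=-Z_0^{-1}=M+O(c|c'|)$ is a bounded $1$-local element of $M_L$.
In particular $Q_k(G_0)\lesssim k$, and all six claims hold. We now fix consecutive
division points $s<t$ and assume (i)--(vi) at time $s$. Note that
$t-s\le\eta_s=K\eta_t$.

On $[s,t]$ we use the random characteristic
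\[
d\widetilde Z_u=-S(\tg_u)\,du,\qquad\widetilde Z_s=Z_s,\qquad
\tG_u:=(W_u-\widetilde Z_u)^{-1}.
\]
Here $\tg_u,\tT_u,\tT_u^+$ are built from $\tG_u$. We stop at
\[
\tau:=t\wedge\inf\big\{u\ge s:\|\tg_u-M\|\ge N^{-\eps/2}\ \text{ or }\
Q_L(\tG_u)\ge Kq_t\big\}.
\]
We work on the event $\{\tau>s\}$. It is determined at time $s$, and it has high
probability. For $u\le\tau$,
\begin{equation}\label{e:D}
Z_u-\widetilde Z_u=\int_s^uS(\tg_v-M)\,dv=o(\eta_u).
\end{equation}
So the flow exists up to $\tau$, and Lemma \ref{l:static} applies to $\tG_u$. By It\^o's
formula,
\begin{equation}\label{e:sde}
d\tG=-\tG\,dW\,\tG,\qquad d\tT=\tT S\tT\,du+d\mathcal N,
\end{equation}
where $\mathcal N_s=0$ and
$d\mathcal N(b):=-\av{\tG\,dW\,\tG b\tG^*}-\av{\tG b\tG^*\,dW\,\tG^*}$. The same
equation holds for $\tT^*$ and $\tT^+$, with the adjoints moved or removed.

We first study the equation without noise. Let $P_u:=R_{u-s}(T_s)$ and
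$P_u^+:=R_{u-s}(T_s^+)$.

\begin{lemma}\label{l:P}
For $u\in[s,t]$, the maps $P_u,P_u^*,P_u^+$ have both norms at most $C/\eta_u$, where
$C$ depends only on $\kappa$. Moreover, $P_u$ is $\ell_t$-local, and
$\sup_u\|P_u-\Theta_u\|\prec N^{-\eps/2}\eta_s^{-1}$.
\end{lemma}
\begin{proof}
Put $h:=u-s$ and $\mathbf G:=G_s\oplus G_s^*$. The map
$\mathbf T(b):=\av{\mathbf Gb\mathbf G^*}$ on $M_2\otimes M_L$ is completely positive.
Its blocks include $T_s$, $T_s^*$ and $T_s^+$. We let $S$ act blockwise. The Ward
identity gives $\mathbf T(\Gamma_s)=\mathbf T^*(\Gamma_s)=\im g_s$. Since
$\Gamma_s-\Gamma_u=hS(\im M)$, we have
$hS\mathbf T(\Gamma_s)\le\Gamma_s-\Gamma_u/2$. Hence
$\mathbf P:=\sum_{j\ge0}\mathbf T(hS\mathbf T)^j$ converges, and telescoping gives
$\mathbf P(\Gamma_u/2)\le\im g_s$. The same holds for $\mathbf P^*$. This proves the
first claim.

Let $\mathcal U:=1+h\Theta_uS_0=(1-h\Theta_sS_0)^{-1}$, which has norm $O(K)$. Let
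$\cE:=T_s-\Theta_s+h\Theta_sS'T_s$, so that $\|\cE\|\prec\chi/\eta_s$. Direct
multiplication gives $(1-h\Theta_sS_0)(P_u-\Theta_u)(1-hST_s)=\cE$. Thus
$P_u-\Theta_u=\mathcal U\cE(1+hSP_u)$, and iteration gives
\begin{equation}\label{e:series}
P_u-\Theta_u=\sum_{j\ge0}(h\,\mathcal U\cE S)^j\,\mathcal U\cE(1+hS\Theta_u).
\end{equation}
The ratio of this series is $\prec K\chi\le N^{-\eps/2}$, and all factors are
$\ell_t$-local. The other claims follow.
\end{proof}

The next lemma shows that the partial transpose controls the noise.

\begin{lemma}\label{l:ric}
There is $C_0\ge3$, depending only on $\kappa$, with the following property. If
$\Lambda\ge1$ is deterministic and $\sup_{u\le\tau}\|\tG_u^\sP\|\prec\Lambda$, then
\begin{equation}\label{e:ric}
\sup_{u\le\tau}\|\tg_u-g_s\|\prec\frac\Lambda N,\qquad
\sup_{u\le\tau}\|\tT_u-P_u\|\prec\frac{K^{C_0}\Lambda}{N\eta_t}.
\end{equation}
Moreover, for fixed $u$ and for $b\in M_L$ determined at time $s$,
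\begin{equation}\label{e:op}
1_{u\le\tau}\|\tT_u(b)-P_u(b)\|\prec N^{-\eps/2}\eta_s^{-1}\|b\|.
\end{equation}
The same bounds hold for the pairs $(\tT^*,P^*)$ and $(\tT^+,P^+)$.
\end{lemma}
\begin{proof}
For a matrix martingale $Y$, we call $\int dYdY^*$ and $\int dY^*dY$ its row and column
variations. For block matrices $X,X'$, put $F_j:=X'^\sP a_j^{\top}X^\sP$. Then
\[
\av{X\,dW\,X'}_{xy}=\sum_j\av{dw_j\,(F_j)_{yx}}.
\]
The two variations of $\av{X\,dW\,X'}$ are therefore the transposes of
$N^{-2}\sum_j\av{F_j^*F_j}du$ and $N^{-2}\sum_j\av{F_jF_j^*}du$. Their norms are at most
\begin{equation}\label{e:v1}
CN^{-2}\big(\|X^\sP\|^2\tn{X'}^2+\|X'^\sP\|^2\tn X^2\big)du,
\end{equation}
and their common trace is at most
\begin{equation}\label{e:v2}
CN^{-3}\min\big\{\|X^\sP\|^2\|X'\|_2^2,\ \|X'^\sP\|^2\|X\|_2^2\big\}du.
\end{equation}
Take $X=X'=\tG$ in \eqref{e:v1}. Since $\int\eta_u^{-1}du\lesssim\log N$, Lemma
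\ref{l:mart} gives the first bound in \eqref{e:ric}.

Next, regard $\mathcal N$ as an $L^2\times L^2$ matrix. By \eqref{e:ward}, we have
$\|\tG b\tG^*\|_2^2\lesssim N\eta_u^{-3}\|b\|_2^2$. So \eqref{e:v2} gives
\[
(b,d\mathcal N^*d\mathcal N\,b)\lesssim N^{-2}\|\tG^\sP\|^2\eta_u^{-3}\|b\|_2^2\,du.
\]
The adjoint of $d\mathcal N$ has the same form, with $\tG$ and $\tG^*$ exchanged. Lemma
\ref{l:mart} now gives $\sup_{u\le\tau}\|\mathcal N_u\|\prec\Lambda/(N\eta_t)$. By
\eqref{e:sde},
\[
d(\tT-P)=\big[\tT S(\tT-P)+(\tT-P)SP\big]du+d\mathcal N.
\]
The coefficients have norm at most $C/\eta_u$, with $C$ depending only on $\kappa$.
Gronwall's inequality therefore costs a factor $K^{2C}$. This proves \eqref{e:ric}.

For \eqref{e:op}, let $b_v:=b+(u-v)SP_u(b)$ for $v\in[s,u]$. Then
$\|b_v\|\lesssim K\|b\|$ and $P_v(b_v)=P_u(b)$. The process $Y_v:=\tT_v(b_v)-P_u(b)$
starts at $0$ and solves $dY=\tT S(Y)dv+d\mathcal N(b_v)$. By \eqref{e:v1} and
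\eqref{e:prod}, both variations of $d\mathcal N(b_v)$ are at most
$CN^{-2}(Kq_t)^2\|b_v\|^2\eta_v^{-3}dv$. Lemma \ref{l:mart} and Gronwall's inequality
give $1_{u\le\tau}\|Y_u\|\prec K^{C+3}N^{-\eps}\|b\|/\eta_s$. This implies \eqref{e:op}.
Nothing in the proof depends on the position of the adjoints.
\end{proof}

By the definition of $\tau$, we may always take $\Lambda=Kq_t$. Lemmas \ref{l:P} and
\ref{l:ric} then give
\begin{equation}\label{e:crude}
\sup_{u\le\tau}\|\tg_u-M\|\prec K^2N^{-\eps},\qquad
\sup_{u\le\tau}\|\tT_u-\Theta_u\|\prec N^{-\eps/2}\eta_s^{-1}.
\end{equation}

\begin{lemma}\label{l:loc}
The matrices $\tG_u$ are $\ell_t$-local, simultaneously for all $u\le\tau$.
\end{lemma}
\begin{proof}
Fix $a\in(0,\eps/2)$, and let $r_0:=N^a\ell_t$. Write $X^{>r}$ for the part of $X$ with
$|x-y|>r$. We first show that, for each fixed $u$,
\begin{equation}\label{e:far}
1_{u\le\tau}\sup_{r\ge r_0}\tn{\tG_u^{>r}}^2\prec N^{-a}\eta_u^{-1}.
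\end{equation}
Let $d:=\operatorname{diag}(e^{i\alpha x})$ and $X^\alpha:=d^*Xd$. Then
\[
\av{(\tG-\tG^\alpha)(\tG-\tG^\alpha)^*}=\tT(1)+d^*\tT(1)d-\tT(d^*)d-d^*\tT(d).
\]
By \eqref{e:op}, replacing $\tT$ with $P$ costs $\prec N^{-\eps/2}/\eta_u$. After this
replacement, the right side is $O(1/\eta_u)$ and vanishes at $\alpha=0$. Since $P_u$ is
$\ell_t$-local, it is a trigonometric polynomial in $\alpha$ of degree $\prec\ell_t$, up
to a negligible error. We apply Bernstein's inequality, and we repeat the argument with
$\tT^*$. This gives
\[
1_{u\le\tau}\tn{\tG-\tG^\alpha}^2\prec(|\alpha|\ell_t+N^{-\eps/2})\eta_u^{-1}.
\]
Let $G^\flat$ be the average of $\tG^\alpha$ against the Fej\'er kernel of degree
$\lfloor r_0\rfloor$. The average of $|\alpha|^{1/2}$ is $O(r_0^{-1/2})$, so
$1_{u\le\tau}\tn{\tG-G^\flat}^2\prec N^{-a}/\eta_u$. For $r\ge r_0$ we have
$\tG^{>r}=(\tG-G^\flat)^{>r}$. The map $X\mapsto X-X^{>r}$ is an average of $X^\alpha$
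against a Dirichlet kernel, so it costs a factor $O(\log N)$ in $\tn\cdot$. This proves
\eqref{e:far}.

We now improve \eqref{e:far} to a negligible bound. Let $r\ge4r_0$, and split
$\tG=X_0+X_1+X_2$ according to whether $|x-y|$ lies in $[0,r_0]$, $(r_0,r/3]$ or
$(r/3,\infty)$. Since $dW$ is block tridiagonal,
\[
(\tG\,dW\,\tG)^{>r}=\Big(X_0\,dW\,\tG^{>r-2r_0}+\tG^{>r-2r_0}\,dW\,X_0
+X_2\,dW\,\tG^{>r_0}+X_1\,dW\,X_2\Big)^{>r}.
\]
The quadratic variation of $X\,dW\,X'$ in $\|\cdot\|_2$ is at most
$C\min\{\tn X^2\|X'\|_2^2,\|X\|_2^2\tn{X'}^2\}du$. Set
$\mu_u(r):=\mathbb E\|\tG_{u\wedge\tau}^{>r}\|_2^2\lesssim N^6$. By \eqref{e:sde} and
\eqref{e:far}, for any $D$,
\[
\partial_u\mu_u(r)\le C\eta_u^{-1}\big[\mu_u(r-2r_0)+N^{-a/2}\mu_u(r/3)\big]+O(N^{-D}).
\]
Fix $j\ge1$, and let $\nu_u:=\sup_{0<r\le L}(r/r_0)^j\mu_u(r)$. By (i), we have
$\nu_s\le C_jN^6$. The range $r\le4jr_0$ contributes at most $C_jN^6$ to $\nu_u$. For
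$r\ge4jr_0$, we have $(r/(r-2r_0))^j\le2$. Also $3^jN^{-a/2}\le1$ for large $N$. Hence
\[
\nu_u\le C_jN^6+3C\int_s^u\eta_v^{-1}\nu_v\,dv .
\]
It follows that $\mu_t(N^ar_0)\le C_jK^{3C}N^{6-aj}$, where $C$ does not depend on $j$.
Doob's inequality completes the proof, since $j$ and $a$ are arbitrary.
\end{proof}

It remains to control the flattenings. We prove the following estimate in Section
\ref{s:Q}.

\begin{prop}\label{p:Q}
We have $\sup_{u\le\tau}Q_L(\tG_u)\prec q_t$ and
$\sup_{u\le\tau}Q_{\ell_t}(\tG_u)\prec\eta_t^{-1}$.
\end{prop}

\subsection{Proof of Theorems \ref{t:ind}, \ref{t:res} and \ref{t:dyn}}
\begin{proof}[Proof of Theorem \ref{t:ind}]
Put $h:=t-s$. By \eqref{e:crude}, Proposition \ref{p:Q} and continuity, $\tau=t$ with
high probability. By Proposition \ref{p:Q} and Lemma \ref{l:loc}, we may use
\eqref{e:ric} with $\Lambda=\min\{q_t,\eta_t^{-1}\}\lesssim N\delta_t$. By \eqref{e:D},
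the matrix $D:=Z_t-\widetilde Z_t$ is $\ell_t$-local, and
\[
\|D-hS(g_s-M)\|\prec\eta_s\delta_t,\qquad\gamma:=\|D\|/\eta_t\prec K^2\delta_t.
\]
We pass from $\tG_t$ to $G_t$ by Lemma \ref{l:static}. This gives (i), the first bound
in (ii), and
\begin{equation}\label{e:step}
\|T_t-P_t\|+\|T_t^+-P_t^+\|\prec K^{C_0}\delta_t\eta_t^{-1}.
\end{equation}
The second bound in (ii) also follows, because
\[
K^2\delta_tq_t\le K^2(N^{-1}+c|c'|)L\eta_t^{-1}+K^3N^{-\eps}\eta_t^{-1}\lesssim\eta_t^{-1}.
\]

\emph{Proof of (iii) and (iv).} Lemma \ref{l:static} and \eqref{e:ric} give
\[
\|g_t-M\|\prec K\delta_t+\|\tT_t^+(hS(g_s-M))\|.
\]
Suppose that $s=0$. The last term is $O(Kc|c'|)=O(K\delta_t)$, which gives (iii). Claim
(iv) follows from \eqref{e:step} and Lemma \ref{l:theta}(d).

Suppose that $s>0$. Then $\eta_s\le2/K$, so (iv) at time $s$ gives
$\|hST_s^+\|\prec K^{-1}$. Hence $\|P_t^+\|\prec\|T_s^+\|$, and \eqref{e:step} gives
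(iv). We also have $\|hST_s^+\|_\infty\lesssim1$ and
$\|\Phi\|_\infty\le\sqrt L\|\Phi\|$ for every $\Phi$. Use the first bound for boundedly
many powers of $hST_s^+$, and the second for all higher powers. This shows that
$\sum_j\|(hST_s^+)^j\|_\infty\prec1$, so $\|P_t^+\|_\infty\prec\eta_s^{-1}$. By
\eqref{e:op}, the last term in the display is $\prec\|g_s-M\|$. This gives (iii).

\emph{Proof of (v) and (vi) when $\eta_s>\eta_*$.} In this case either
$\eta_s\ge\omega$ or $\eta_s\ge\max\{c,\eta\}\ge\ell\eta/2$. Also
$c|c'|/\eta_*\le|c'|/\omega$. Thus $(N^{-1}+c|c'|)/\eta_s\lesssim N^{-\eps}$, which
implies $K\delta_s\lesssim\delta_t$. We have
\[
P_t-R_t(T_0)=(1+hR_t(T_0)S)\,(T_s-R_s(T_0))\,(1+hSP_t).
\]
The outer factors have norm $O(K)$. So the norm of the left side is
$\prec K^{C_0+2}\delta_s/\eta_s\lesssim K^{C_0}\delta_t/\eta_t$. With \eqref{e:step},
this gives (vi). Lemma \ref{l:theta}(d) then gives (v).

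\emph{Proof of (v) when $\eta_s\le\eta_*$.} Here (vi) is vacuous, and we can no longer
afford to lose a factor $K$ in the relative error. Let $\cE_0:=T_s-\Theta_s$ and
$\mathcal U':=1+hS_0\Theta_t=\Theta_s^{-1}\Theta_t$. In \eqref{e:series}, the terms of
$\mathcal U\cE(1+hS\Theta_t)$ that contain $S'$ are $O(K|c'|/\eta_t)$. By
\eqref{e:step}, it therefore suffices to show that, uniformly in unit vectors
$b,b'\in M_L$,
\begin{equation}\label{e:goal}
|(\mathcal U^*b',\cE_0\,\mathcal U'b)|\prec\chi\eta_t^{-1}.
\end{equation}
Recall that $\|\cE_0\|\prec\chi/\eta_s$, and that $\mathcal U^*$ and $\mathcal U'$ have
norm $O(K)$. So any part of $\mathcal U^*b'$ or of $\mathcal U'b$ that has norm $O(1)$
is harmless. On off-diagonal matrices, both maps have norm $O(1+\eta_sL)=O(1)$ by Lemma
\ref{l:theta}(b). We may thus assume that $b,b'$ are diagonal. On such matrices
$\mathcal U^*=\mathcal U'$.

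Write $\Theta_tb=\rho f$ and $\nabla f_x:=f_{x+1}-f_x$. Lemma \ref{l:theta}(b) gives
\begin{equation}\label{e:form}
(\rho f,\Theta_t^{-1}(\rho f))=\sum_x\rho_x\Gamma^0_{t,x}|f_x|^2
+tc\sum_x\rho_x\rho_{x+1}|\nabla f_x|^2 .
\end{equation}
Since $t\ge3/4$, it follows that $\|f\|_2\lesssim\eta_t^{-1}$ and
$\|\nabla f\|_2^2\lesssim(c\eta_t)^{-1}$. Moreover,
\[
\mathcal U'b=\Gamma^0_sf+s\mathcal Df=\Gamma_s^0f+(s/t)(b-\Gamma_t^0f),
\]
and the last term has norm $O(1)$. Define $f'$ from $b'$ in the same way. It remains to
bound $(\Gamma_s^0f',\cE_0(\Gamma^0_sf))$.

By \eqref{e:Z}, we can write
$\Gamma_s=(\Gamma_s^0)^{1/2}(1+X)(\Gamma^0_s)^{1/2}$, where $X$ is banded and
$\|X\|\lesssim|c'|$. The matrix $Y:=(\Gamma_s^0)^{1/2}(1+X)^{1/2}$ is $1$-local, and
$YY^*=\Gamma_s$. Put $\widehat G:=Y^*G_sY$, and define the real matrix
\[
F_{xy}:=\av{\widehat G_{xy}(\widehat G_{xy})^*}
-\Gamma^0_{s,x}\,\Theta_s(e_{yy})_{xx}\,\Gamma^0_{s,y}.
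\]
The first term equals $(Ye_{xx}Y^*,T_s(Ye_{yy}Y^*))$. Hence $F$ is $\ell_s$-local,
$\|F\|\prec\chi\eta_s$, and
\[
(\Gamma_s^0f',\cE_0(\Gamma^0_sf))=(f',Ff)+O(K|c'|\eta_t^{-1}).
\]
By the two Ward identities and Lemma \ref{l:theta}(a), the $x$-th row sum and the $x$-th
column sum of $F$ are both \emph{exactly} equal to
\[
d_x:=(Y^*(\im g_s)Y)_{xx}-\Gamma^0_{s,x}\rho_x .
\]
By (iii), $|d_x|\prec K^2N^{-\eps}\eta_s$. Since $\eta_s\le c$, we have
$\ell_s^2\lesssim c/\eta_s$. Lemma \ref{l:parts}, applied to $F-\operatorname{diag}(d)$,
now gives
\[
|(f',Ff)|\prec\frac{K^2N^{-\eps}\eta_s}{\eta_t^2}
+\frac c{\eta_s}\cdot\chi\eta_s\cdot\frac1{c\eta_t}\lesssim\frac\chi{\eta_t}.
\]
This proves \eqref{e:goal}. There are only $J$ steps, so the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:res}]
Change $Z_1=Z_1^0$ to $E_x+i\eta$ at all sites of $\II$ except the endpoints. Let $G'$
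be the resulting resolvent. Lemma \ref{l:static} applies with
$\gamma\lesssim N^{-2\eps}$, so $G'$ is $\ell$-local. Extend $G'$ by zero outside $\II$.
Then $(\cK-E-i\eta)G'1_\BB-1_\BB$ involves only the two boundary rows of $G'1_\BB$.
These are negligible, because the distance from $\BB$ to the boundary is
$\asymp L\gtrsim N^\eps\ell$. Hence $(\cG-G')1_\BB$ is negligible.

On diagonal matrices, $\Theta_1^{-1}=|m|^{-2}-S_0$ agrees with $\eta/\rho-c\Delta$ away
from the endpoints. The same argument shows that $\Theta_1$ and $\Theta$ agree on $\BB$
up to a negligible error. Theorem \ref{t:ind} at $s=1$ now gives (a)--(c), with an extra
factor $K^{C_0+2}$. This factor can be dropped, since $J$ is arbitrary and $C_0$ does not
depend on $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dyn}]
We may assume that $\|A\|,\|B\|,\|C\|\le3$. Let $\alpha:=\xi/(\lambda\sqrt t)$, which
tends to $0$. Give matrix-valued functions of $\theta$ the inner product
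$(F,F'):=\int\av{F^*F'}\frac{d\theta}{2\pi}$. The formula
\[
(\mathcal V_vF)(\theta):=U(v;\theta+\alpha)^*F(\theta+\omega v)U(v;\theta)
\]
defines a unitary group. By Parseval's identity, the sum in the theorem equals
$(f^2(H),\mathcal V_t1)+o(1)$. So it suffices to prove that, for bounded continuous
$f_1,f_2$,
\begin{equation}\label{e:lim}
(f_1(H),\mathcal V_tf_2(H))\to\int\overline{f_1}f_2\,e^{-\xi^2\varrho}\,d\sigma .
\end{equation}
Wigner's theorem gives $(f(H),f(H))\to\int|f|^2d\sigma$, since $c'\to0$. By density and
polarization, we may assume that $f_1=f_2=f$ is complex, smooth and compactly supported
in $(-2,2)$.

Fix $\beta>0$, and let $\eta:=\beta/(2t)$. Then $\ell\asymp\lambda\sqrt t$, and
\eqref{B} holds with $\eps/3$ in place of $\eps$. The integral kernel of $\cG$ is
\[
\cG(\theta',\theta)=\frac i\omega\sum_{v\ge0:\ \theta+\omega v\equiv\theta'}
e^{iv(E+i\eta)}U(v;\theta).
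\]
The resolvent $\cG^\alpha$ associated with $H(\cdot+\alpha)$ has blocks
$e^{-i\alpha(x-y)}\cG_{xy}$. Integration over a period in $E$ removes the cross terms
between different $v$. Thus
\begin{equation}\label{e:lap}
2\eta\int_0^\infty e^{-2\eta v}(f(H),\mathcal V_vf(H))\,dv
=\frac\eta{\pi N}\int_0^\omega\tr\big[(\cG^\alpha)^*f(H)\cG\overline f(H)\big]dE .
\end{equation}

We next replace $f(H)$ by $f(\mathsf E)$, where
$\mathsf E:=\operatorname{diag}(E_x)=E+i\omega\partial_\theta$. Let $\psi$ be a unit
vector with $\cK\psi=(E+\mu)\psi$. Then
$(e^{iv\mathsf E}\psi)(\theta)=e^{-iv\mu}U(-v;\theta)\psi(\theta)$. Also
$U(-v;\theta)=e^{ivH(\theta)}+O(\omega v^2)$. Fourier inversion gives
$\|(f(H)-f(\mathsf E))\psi\|\lesssim\min\{1,|\mu|+\omega\}$. Summing over an eigenbasis,
we get
\[
\int_0^\omega\|(f(H)-f(\mathsf E))\cG\|_2^2\,dE\lesssim
N\int_{\mathbb R}\frac{\min\{1,\mu^2+\omega^2\}}{\mu^2+\eta^2}\,d\mu=o(N/\eta).
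\]
The same holds for $\cG^*$, while $\int_0^\omega\|\cG\|_2^2dE=\pi N/\eta$. Put
$\varphi_x:=\overline f(E_x)e^{-i\alpha x}$. Up to $o(1)$, the right side of
\eqref{e:lap} is thus the average over $E\in[0,\omega]$ of
$\pi^{-1}\eta\omega(\varphi,\cT\varphi)$.

By Theorem \ref{t:res}(c), we may replace $\cT$ with $\Theta$. Taylor expansion gives
\[
(\eta/\rho-c\Delta)\frac{\varphi}{\eta/\rho+c\alpha^2}=\varphi+O(\ell\omega+\ell^{-2})
\]
entrywise, with an error supported on $O(\omega^{-1})$ sites. Since
$\|\Theta\|\le\eta^{-1}$ and $c\alpha^2/\eta=\xi^2/\beta$, we conclude that
\eqref{e:lap} converges in probability to
\[
\int|f|^2\frac{\beta}{\beta+\xi^2\varrho}\,d\sigma .
\]

By the spectral theorem, $(f(H),\mathcal V_{rt}f(H))=\int e^{iry}\mu_N(dy)$ for a
positive measure $\mu_N$. Let $\mu$ be the positive measure with Fourier transform
$r\mapsto\int|f|^2e^{-|r|\xi^2\varrho}d\sigma$. We have shown that the total mass of
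$\mu_N$ converges to that of $\mu$, and that so does
$\int\beta(\beta-iy)^{-1}\mu_N(dy)$ for each $\beta>0$. By the continuity theorem for
Stieltjes transforms, $\mu_N\to\mu$ weakly in probability. Taking $r=1$ gives
\eqref{e:lim}.
\end{proof}

\section{Bounds on the flattenings}\label{s:Q}
In this section we prove Proposition \ref{p:Q}. We treat its two claims together. Let
$(k,q)$ be either $(L,q_t)$ or $(N^a\ell_t,N^a\eta_t^{-1})$, with $a>0$ fixed. It
suffices to show that $\sup_{u\le\tau}Q_k(\tG_u)\prec q$. By Theorem \ref{t:ind}(ii) at
time $s$, the bound $\ell_t/\ell_s\le\eta_s/\eta_t$, and Lemma \ref{l:theta}(c),
\begin{equation}\label{e:in}
Q_k(G_s)\prec q,\qquad\|\Ch(\Pi_I\Theta_u)\|\prec q\quad\text{for }|I|\lesssim k,\
u\in[s,t].
\end{equation}
Fix $a'\in(0,\eps)$. Let $\tau'$ be the minimum of $\tau$ and the first time at which
$Q_k(\tG_u)\ge N^{a'}q$. We will show that $\sup_{u\le\tau'}Q_k(\tG_u)\prec N^{a'/2}q$.
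Then $\tau'=\tau$ with high probability, and the proposition follows because $a'$ is
arbitrary.

Below, $I$ is an interval with $|I|\le k$, and $I'$ is its $k$-neighborhood in $\II$. By
Lemma \ref{l:loc}, a bounded product of our matrices or maps connects $I$ to
$\II\setminus I'$ only through negligible terms. We omit such terms.

\begin{lemma}\label{l:R}
We have $\sup_{u\le\tau'}N^{-1}\|(1_I\tG_u)^\sR\|^2\prec q$.
\end{lemma}
\begin{proof}
Let $X_u:=(1_I\tG_u)^\sR$, so that $X_uX_u^*=N\Ch(\Pi_I\tT_u)$. By \eqref{e:sde}, $X$ is
a martingale with row variation $N\int\Ch(\Pi_I\tT_vS\tT_v)dv$. To bound the column
variation, take $b\in M_N$ with $\|b\|_2=1$. Then
\begin{align*}
\sum_{x\in I,\,y}|\tr(b\,d\tG_{xy})|^2
&=\frac1N\sum_j\|\tG^\sP a_j^\top(1\otimes b)(1_I\tG)^\sP\|_2^2\,du\\
&\lesssim\frac1N\|\tG^\sP\|^2\|\pt(1_I\tG\tG^*)\|\,du
\lesssim\frac{(Kq_t)^2N^{a'}q}{N\eta_u}\,du .
\end{align*}
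Since $q_t\lesssim N^{1-\eps}$, the column variation up to $\tau'$ is at most $Nq$.

Write $\Phi\le\Phi'$ if $\Phi'-\Phi$ is completely positive. The map
$\mathcal J(b):=(\tr b)1$ has Choi matrix $1$. We apply the matrix inequality of Lemma
\ref{l:mart} to $X-X_s$, with $r=(\log N)^2$, and we use \eqref{e:in}. With high
probability, for all $u\le\tau'$,
\begin{equation}\label{e:cp}
\Pi_I\tT_u\le q'\mathcal J+2r\int_s^u\Pi_I\tT_vS\tT_v\,dv,\qquad\text{where }q'\prec q .
\end{equation}
This order is preserved by composition with completely positive maps. Moreover, for
completely positive $\Phi,\Phi_1,\Phi_2$,
\begin{equation}\label{e:ideal}
\|\Ch(\Phi_1\Phi\Phi_2)\|\le\|\Phi_1(1)\|\,\|\Ch(\Phi)\|\,\|\Phi_2^*(1)\|.
\end{equation}
Indeed, $\Phi\le\|\Ch(\Phi)\|\mathcal J$, and
$\Ch(\Phi_1\mathcal J\Phi_2)=\Phi_1(1)\otimes\Phi_2^*(1)^\top$.

Fix an integer $n$. We insert \eqref{e:cp} repeatedly into the leftmost factor of its
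own integrand, until there are $n$ integrals. Recall that
$\|\tT_v(1)\|+\|\tT_v^*(1)\|\lesssim\eta_v^{-1}$ and $\int\eta_v^{-1}dv\lesssim\log N$.
By \eqref{e:ideal}, each term containing $\mathcal J$ has a Choi matrix of norm
$\prec q$. Hence
\begin{equation}\label{e:it}
\|\Ch(\Pi_I\tT_u)\|\prec q+\sup_{s\le v_n\le\dots\le v_1\le\tau'}
\eta_{v_1}\cdots\eta_{v_n}
\big\|\Ch(\Pi_I\tT_{v_n}S\tT_{v_n}S\tT_{v_{n-1}}\cdots S\tT_{v_1})\big\|.
\end{equation}

The product has $n+1$ factors $\tT$. Write $\tT_v=\Theta_v+\cE_v$ in each of them, and
expand. Consider first a term with at least one factor $\Theta_{v_i}$. Writing each
$\cE_v$ again as $\tT_v-\Theta_v$, we obtain a signed sum of boundedly many completely
positive products that contain $\Theta_{v_i}$. By locality, we may replace this factor
with $\Pi_{I'}\Theta_{v_i}$. By \eqref{e:ideal} and \eqref{e:in}, the contribution to
\eqref{e:it} is $\prec q\,\eta_{v_i}/\eta_{v_n}\le q$.

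In the remaining term all $n+1$ factors are $\cE$. For any map $\Phi$, we have
$\|\Ch(\Phi)\|\le\|\Ch(\Phi)\|_2\le L\|\Phi\|$. By \eqref{e:crude}, the contribution of
this term is $\prec LN^{-(n+1)\eps/2}\eta^{-1}$. This is at most $1$ if $n$ is large
enough.
\end{proof}

\begin{lemma}\label{l:PT}
We have
$\sup_{u\le\tau'}\big(\|\pt(1_I\tG_u)\|+\|(1_I\tG_u)^\sP\|\big)\prec N^{a'/2}q$.
\end{lemma}
\begin{proof}
Let $w$ be a GUE Brownian motion. Consider $\sum_iX_i\,dw\,Y_i$, where the $X_i$ have
$N$ columns and the $Y_i$ have $N$ rows. Let $\operatorname{Gram}(Y)$ have entries
$N^{-1}\tr Y_iY_{i'}^*$, and define $\operatorname{Gram}(X)$ in the same way. The row
variation is $\sum_{i,i'}X_i\operatorname{Gram}(Y)_{ii'}X_{i'}^*du$, and the column
variation is analogous. They are at most
\begin{equation}\label{e:gram}
\|\operatorname{Gram}(Y)\|\sum_iX_iX_i^*\,du\qquad\text{and}\qquad
\|\operatorname{Gram}(X)\|\sum_iY_i^*Y_i\,du,
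\end{equation}
respectively. Let $e_x$ be the coordinate vectors of $\mathbb C^\II$. By \eqref{e:sde},
\begin{align*}
d\pt(1_I\tG)&=-\sum_j\sum_{x\in I,\ p\in I'}\tG_{xp}\,dw_j\,(a_j\tG)_{px},\\
d(1_I\tG)^\sP&=-\sum_j\sum_{x\in I,\ p,y\in I'}(e_y\otimes\tG_{xp})\,dw_j\,
(e_x^\top\otimes(a_j\tG)_{py}).
\end{align*}
In both lines, each Gram matrix is a submatrix of the Gram matrix of the blocks of
$1_I\tG$ or of $1_{I'}a_j\tG$, or a direct sum of such submatrices. The $a_j$ are
tridiagonal contractions, so these have norm $\prec q$ by Lemma \ref{l:R}.

The sums $\sum X_iX_i^*$ and $\sum Y_i^*Y_i$ have norms at most $\|\pt(1_I\tG\tG^*)\|$
and $\|\pt(1_{I'}\tG^*\tG)\|$. By \eqref{e:ward}, these are $O(N^{a'}q/\eta_u)$. By
\eqref{e:gram}, all variations up to $\tau'$ are thus $\prec N^{a'}q^2$. Lemma
\ref{l:mart} and \eqref{e:in} finish the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:Q}}
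Lemmas \ref{l:R} and \ref{l:PT}, with a union bound over $I$, give
$\sup_{u\le\tau'}Q_k(\tG_u)\prec N^{a'/2}q$. As explained after \eqref{e:in}, this
proves the proposition.\qed

\section{Optimality and remaining questions}\label{s:opt}
The condition $N\ell\eta\gg1$ in Theorem \ref{t:res} cannot be relaxed. Beyond the time
$t_*$, the local law and the decay on the scale $\ell$ contradict each other.

\begin{prop}
Suppose that $N\ell\eta\le N^{-\eps}$, and let $R:=N^{\eps/2}\ell$. For large $N$, no
realization of $H$ satisfies
\[
\tfrac12\le\im\av{\cG_{yy}}\le2,\qquad\sum_{|x-y|>R/2}\cT_{xy}\le\frac1{4\eta}
\]
for all $|E|\le1$ and $|y|\le R$.
\end{prop}
\begin{proof}
Suppose that some realization does. Let $I:=[-R,R]$ and $F(z):=1_I(\cK-z)^{-1}1_I$. For
$z=E+i\eta$ with $|E|\le1$, the Ward identity gives $\|F\|_2^2\gtrsim NR/\eta$. On the
other hand, $\|\im F\|_2\le\tr\im F\lesssim NR$. Since $NR\eta\to0$,
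\[
\operatorname{Re}\tr F^2=\|F\|_2^2-2\|\im F\|_2^2\ge c_0NR/\eta
\]
for a universal $c_0>0$. We also have
$\int_{\mathbb R}\|F(E+i\eta)\|_2^2dE\lesssim NR/\eta$. Apply the Poisson formula at
height $h\in(0,1)$ to the bounded analytic function $\tr F(\cdot+i\eta)^2$. It gives
\[
CNRh^{-2}\ge\operatorname{Re}\tr F(i\eta+ih)^2\ge(c_0/2-Ch)NR/\eta .
\]
For a small fixed $h$, this contradicts $\eta\to0$.
\end{proof}

This proposition does not show that absorption stops after $t_*$. That half of the
conjecture remains open. We have also not treated real symmetric matrices, or a linearly
polarized drive with $\lambda^2\gtrsim\omega$. In the latter regime $S'$ is no longer a
small perturbation, and Lemma \ref{l:theta}(d) would have to be replaced.

\appendix
\section{Auxiliary estimates}\label{s:aux}
\begin{proof}[Proof of Lemma \ref{l:theta}]
Since $|m_x|<1$, the series
$\Theta_u=\sum_j(u\mathcal W^{-1}S_0)^j\mathcal W^{-1}$ converges. Its terms are
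completely positive. Both $\mathcal W$ and $S_0$ preserve each space
$\mathcal H_n:=\operatorname{span}\{e_{x,x+n}\}$. On $\mathcal H_0$, the map
$\Theta_u^{-1}$ is the real symmetric tridiagonal matrix $|m|^{-2}-uS_0$. The formula in
(b) follows from $\rho|m|^{-2}=\eta+\rho$. Taking $f=1$ gives the identities in (a). In
particular, $\|\Theta_u\|\lesssim\eta_u^{-1}$.

The arguments of the $m_x$ lie in a compact subset of $(0,\pi)$. They increase with
slope $\asymp\omega$, because $\im(m'/m)=\im(m^{-1}-m)^{-1}\asymp1$. On $\mathcal H_n$
with $n\ne0$, the multiplier $\im(m_x\overline m_{x+n})^{-1}$ therefore has a fixed sign
and modulus $\gtrsim|n|\omega$. Since $S_0$ is self-adjoint,
\begin{equation}\label{e:off}
\|\Theta_u|_{\mathcal H_n}\|\lesssim L/|n| .
\end{equation}
This completes the proof of (b).

Let $\vartheta_{xy}:=\Theta_u(e_{yy})_{xx}$. By the identity \eqref{e:form}, which holds
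at every time, $\vartheta^{-1}\gtrsim\eta_u$ as a matrix. For $|\alpha|\le1$,
conjugation by $e^{\alpha x}$ changes the symmetric part of $\vartheta^{-1}$ by
$O(c\alpha^2)$. Hence, for some $c_1>0$,
\[
\vartheta_{xy}\lesssim\eta_u^{-1}e^{-c_1|x-y|/\ell_u}.
\]
We also have $\vartheta_{xy}\lesssim(\ell_u\eta_u)^{-1}$. This is immediate if
$c<\eta_u$. If $c\ge\eta_u$, then $u\ge3/4$, and the bound follows from \eqref{e:form}
and the inequality $|f_x|^2\lesssim\ell_u^{-1}\|f\|_2^2+\ell_u\|\nabla f\|_2^2$.

The Choi matrix of $\Theta_u$ is positive semidefinite, with diagonal entries
$\vartheta_{xy}$. Thus
$|\Theta_u(e_{yy'})_{xx'}|\le(\vartheta_{xy}\vartheta_{x'y'})^{1/2}$, which gives
locality. The Choi matrix is also block diagonal, with blocks labelled by $x-y$. Each
block of $\Ch(\Pi_I\Theta_u)$ has trace $O(|I|(\ell_u\eta_u)^{-1})$. By \eqref{e:off},
its off-diagonal entries are $O(L/|x-x'|)$. The Schur test bounds its norm by
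$O((\ell_u\eta_u)^{-1}+L\log L)$. This proves (c).

For (d), let $\mathcal W^+(b):=m^{-1}bm^{-1}$. By \eqref{e:Z}, we have
$R_u(T_0^+)^{-1}=\mathcal W^+-uS_0+O(|c'|)$. Let $\|b\|_2=1$ and
$y:=\|(\mathcal W^+-uS_0)b\|_2$. Then $\|uS_0b\|_2\ge1-y$. The spectrum of $uS_0$ lies
in $[0,1]$, so $\|b-uS_0b\|_2^2\le1-\|uS_0b\|_2^2\le2y$. By \eqref{e:gap},
\[
1\lesssim\|(\mathcal W^+-1)b\|_2\le y+\sqrt{2y}.
\]
Thus $y\gtrsim1$, which proves the first claim.

Finally, let $\mathcal X:=\Theta_u^{-1}-(T_0^{-1}-uS)$, where
$T_0^{-1}(b)=Z_0bZ_0^*$. By \eqref{e:Z}, $\|\mathcal X\|\lesssim|c'|$. The terms of
first order in $c'$ map diagonal matrices to off-diagonal ones. So the compression of
$\mathcal X$ to $\mathcal H_0$ is $O(c|c'|)$. Let $\mathcal A$ be multiplication by
$\eta_u^{-1/2}$ on $\mathcal H_0$, and by $\min\{L,\eta_u^{-1}\}^{1/2}$ on its
complement. Then $\|\mathcal A^{-1}\Theta_u\mathcal A^{-1}\|\lesssim1$, and
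\[
\|\mathcal A\mathcal X\mathcal A\|\lesssim\frac{c|c'|}{\eta_u}
+|c'|\sqrt{\frac L{\eta_u}}+|c'|L\lesssim N^{-\eps}\Big(1+\frac{\eta_*}{\eta_u}\Big).
\]
Here we used $|c'|L\lesssim N^{-2\eps}$, $c\lesssim L\eta_*$ and $|c'|\le\eta_*$. The
Neumann series gives the second claim.
\end{proof}

The next lemma is a self-normalized form of the matrix Freedman inequality. Its proof is
the usual trace exponential argument \cite{Tr}.

\begin{lemma}\label{l:mart}
Let $X$ be a continuous $d_1\times d_2$ matrix martingale started at $0$, with row and
column variations $\mathsf V$ and $\mathsf V'$. Let $r,\varsigma>0$. With probability at
least $1-(d_1+d_2)e^{-r}$, we have $X_uX_u^*\le r(\mathsf V_u+\varsigma^2)$ at all times
$u$ with $\mathsf V'_u\le\varsigma^2$. In particular, if $d_1,d_2\le N^C$ and both
variations are $\prec\varsigma^2$, then $\sup_u\|X_u\|\prec\varsigma$.
\end{lemma}
\begin{proof}
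Let $Y$ be the Hermitian dilation of $X$, and let $\gamma^2:=2r/\varsigma^2$. The second
derivative of $\tr\exp$ at $F$ in the direction $F'$ is at most $\tr(e^FF'^2)$. By
It\^o's formula,
$\tr\exp\big(\gamma Y-\frac{\gamma^2}2(\mathsf V\oplus\mathsf V')\big)$ is therefore a
nonnegative supermartingale. With the stated probability, it stays below $e^r$. On this
event, for all vectors $v,v'$,
\[
2\gamma\operatorname{Re}v^*X_uv'\le r\,v^*(\varsigma^{-2}\mathsf V_u+1)v+2r\|v'\|^2 .
\]
Now choose $v'=\gamma X_u^*v/(2r)$.
\end{proof}

\begin{lemma}\label{l:parts}
Let $F\in M_L$ have zero row sums and zero column sums. Suppose that $|F_{xy}|\le\nu$
whenever $|x-y|>R$, where $R\ge1$. Then
\[
|(f',Ff)|\lesssim(R^2\|F\|+L^3\nu)\,\|\nabla f'\|_2\|\nabla f\|_2 .
\]
\end{lemma}
\begin{proof}
Summation by parts gives
$(f',Ff)=\sum_{x,y}\overline{\nabla f'_x}\,\widehat F_{xy}\nabla f_y$, where
$\widehat F_{xy}:=(1_{>x},F1_{>y})$. For $x\le y$, the column sums give
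$\widehat F_{xy}=-(1_{\le x},F1_{>y})$. For $x>y$, the row sums give
$\widehat F_{xy}=-(1_{>x},F1_{\le y})$. In both cases, up to $O(L^2\nu)$, only a
submatrix of $F$ of size at most $R\times R$ contributes, and nothing contributes if
$|x-y|\ge R$. Hence $|\widehat F_{xy}|\le R\|F\|1_{|x-y|<R}+L^2\nu$. The Schur test
completes the proof.
\end{proof}

\end{document}
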